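# The isoperimetric problem with power densities: uniqueness beyond symmetry breaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem in $\mathbb R^N$ with perimeter density $|x|^k$ and volume density $|x|^l$ throughout the range where centered balls are unstable and minimizers exist. The minimizer is unique up to rotation. For $N\ge3$ the origin is inside it, on its boundary, or outside its closure according as $l<k$, $l=k$ or $l>k$. In the plane we complete the proof of the conjecture of Díaz, Harman, Howe and Thompson on sectors with density $r^p$. The method also gives a criterion for centered balls to be isoperimetric in warped products with density. In dimensions at least three, this criterion contains the log-convex density theorem and the sharp symmetry theorem for power densities.

## 1. Results

For $\Omega\subset\mathbb R^N$ of locally finite perimeter away from the origin, put
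$$P(\Omega)=\int_{\partial^*\Omega}|x|^k\,d\mathcal H^{N-1},\qquad V(\Omega)=\int_\Omega|x|^l\,dx .$$
A *minimizer* has least $P$ among sets of the same positive finite $V$. Null sets are ignored. This problem is the geometric form of the $L^1$ Caffarelli–Kohn–Nirenberg inequality. We assume
$$k-1<l<\frac{Nk}{N-1}.\tag{1}$$
The other exponents with $k>1-N$ and $l>-N$ are understood. For $l\le k-1$ centered balls minimize, and for $l>Nk/(N-1)$ the infimum is zero [1]. The case $l=Nk/(N-1)$ is the unweighted problem on a round cone.

**Previous results.** Centered balls are stable exactly when
$$l\le l_*:=k-\frac{k}{k+N-1}.$$
They are now known to be the only minimizers in that part of (1). After partial results in [1, 6], this was proved by McGillivray [8] for $N=2$ and by Fan, Li and Zhang [7] for $N\ge3$.

Much less was known for $l>l_*$. When $l=k$, the minimizers are balls through the origin, by Dahlberg, Dubbs, Newkirk and Tran [5] for $N=2$ and Boyer, Brown, Chambers, Loving and Tammen [2] for $N\ge3$. To my knowledge, this was the only solved symmetry-breaking case with $N\ge3$.

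For $N=2$ the problem is equivalent to the one in sectors with density $r^p$. Díaz, Harman, Howe and Thompson [6] showed that, as the angle grows, the minimizers are circular arcs, then *undularies* (nonconstant positive polar graphs of constant generalized curvature), then semicircles. They conjectured the two transition angles. The first follows from [8]. For the second they proved $\pi(p+2)/(2p+2)\le\theta_2\le\pi$.

**Theorem A.** *Let $N\ge3$ and assume (1). For each volume there is exactly one minimizer, up to rotation.*

1. *If $l\le l_*$, it is a centered ball.*
2. *If $l_*<l<k$, it is a smooth domain $\{|x|<R(\theta)\}$, where $\theta\in[0,\pi]$ is the angle from an axis and $R$ is positive and strictly decreasing.*
3. *If $l=k$, it is a ball with the origin on its boundary.*
4. *If $l>k$, it is a smooth body of revolution, diffeomorphic to a ball. Its closure lies in an open half-space $\{x_1>0\}$.*

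Parts 2 and 4, including their uniqueness statements, are new. Parts 1 and 3 receive new proofs.

**Theorem B.** *Let $p>0$, $\theta_1=\pi/\sqrt{p+1}$ and $\theta_2=\pi(p+2)/(2p+2)$. In the planar sector of angle $\theta_0$ with density $r^p$, the isoperimetric curve for each area is unique up to reflection. It is a circular arc about the origin if $\theta_0\le\theta_1$, an undulary if $\theta_1<\theta_0<\theta_2$, and a semicircle through the origin if $\theta_0\ge\theta_2$.*

This proves Conjecture 4.18 of [6] and its equivalent form for two densities, Conjecture 4.22. The value of $\theta_2$ and the uniqueness of the undulary are new. In the plane the boundary passes through the origin for a whole interval of $l$. By Theorem A, that interval collapses to a point in higher dimensions.

For the last theorem, let $m=N-1\ge2$. Give $(0,\infty)\times\mathbb S^m$ the metric $dr^2+f(r)^2g_{\mathbb S^m}$, and weight both perimeter and volume by $e^{\psi(r)}$. We assume that $f>0$ and $\psi$ are smooth and nondecreasing, that $f(0+)=0$, and that $f_r$ and $f\psi_r$ are bounded near $0$.

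**Theorem C.** *Suppose that*
$$-f^2\psi_{rr}\ \le\ m\,(1+ff_{rr}-f_r^2)\ \le\ m\,ff_r\psi_r .\tag{2}$$
*Then centered balls are minimizers. If $\psi_r>0$, they are the only ones.*

The left inequality says that centered spheres are stable, so it is necessary. For $f=r$ and $f=\sinh r$ the middle term vanishes. Thus, for $N\ge3$, Theorem C contains the log-convex density inequalities of Chambers [4] and Silini [12]. It also implies the isoperimetric theorem of [7].

**Method.** As in [2, 4], we symmetrize and study a generating curve. The main tool is the equation for the difference of its two principal curvatures. The function $B$ in Sections 5 and 7 adapts a substitution of Sabatini [11] for Liénard equations.

## 2. The generating curve

We work in the setting preceding Theorem C, with $\psi_r>0$, and do not yet assume (2). Define $t$ by $dt=dr/f$, so that $t\to-\infty$ as $r\to0$. Relative to the cylinder metric $dt^2+g_{\mathbb S^m}$, perimeter has density $A=f^me^\psi$ and volume has density $fA$. Put
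$$c=f_r=(\log f)_t,\qquad D=f\psi_r,\qquad a=mc+D=(\log A)_t,$$
$$S_0=m(1+c_t-c^2),\qquad S=m+a_t-ac=S_0+D_t-cD .$$
Then (2) says that $S\ge0$ and $S_0\le mcD$.

The *power case* is $t=\log|x|$, $f=e^{ct}=cr$, $\psi=Dt$, with constants
$$a=k+m,\qquad c=l+1-k,\qquad D=a-mc,\qquad S=m-ac .$$
Here (1) means $c>0$ and $D>0$, and $l>l_*$ means $S<0$.

**Lemma 1.** *Minimizers are bounded. If $\psi\to\infty$ as $r\to\infty$, they exist for every volume.*

*Proof.* We follow Morgan and Pratelli [10]. Let $\Omega$ have finite volume and perimeter. Write $V_R$ and $P_R$ for its volume and perimeter in $\{r>R\}$, and $v(R)$ for the weighted area of its slice at $R$. Almost every outward ray leaves $\Omega$, and $A$ is nondecreasing. Hence $v(R)\le P_R$ for almost every $R$.

For large $R$, the slices beyond $R$ therefore fill at most half the sphere. The spherical isoperimetric inequality and the coarea formula give
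$$P_R\ge K_m\,e^{\psi(R)/m}\int_R^\infty v^{1-1/m}\,dr\ge K_m\,e^{\psi(R)/m}P_R^{-1/m}V_R .$$
If $\psi\to\infty$, this makes minimizing sequences tight, and existence follows from BV compactness.

For a minimizer, cut at $R$ and restore the volume by a deformation in a fixed compact set. This gives $P_R\le v(R)+KV_R$. Hence $-dV_R/dR\ge K'V_R^{m/(m+1)}$ for large $R$, and $V_R$ vanishes at a finite $R$. ∎

Let $\Omega^*$ be obtained by replacing each spherical slice of $\Omega$ with the cap $\{\theta<\Theta(t)\}$ of the same measure. We use two results of Cagnetti, Perugini and Stöger [3, Theorems 1.1 and 1.2].

* **(S1)** Symmetrization does not increase Euclidean perimeter in any radial Borel set.
* **(S2)** Suppose that $\Theta$ is continuous, that $\{0<\Theta<\pi\}$ is an interval, and that $\Theta$ is locally absolutely continuous there. If $\Omega$ and $\Omega^*$ have finite volume and equal finite Euclidean perimeters, then $\Omega$ is a rotation of $\Omega^*$.

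Our perimeter is Euclidean perimeter with a radial weight. By (S1), applied on annuli, the symmetral $\Omega^*$ of a minimizer is a minimizer.

In $\{r>0\}$, the boundary $\partial\Omega^*$ is smooth off a set of dimension at most $N-8$, and is smooth wherever a tangent cone is a hyperplane [9]. Symmetry confines singular points to the axis. An area-minimizing cone of revolution is a hyperplane, so there are no singular points.

The outermost point of $\Omega^*$ on the axis $\theta=0$ maximizes $t$. Start there and parametrize the generating curve of its boundary component by cylinder arclength $s\in[0,L)$. Primes denote $d/ds$. The outer normal is $\cos\varphi\,\partial_t+\sin\varphi\,\partial_\theta$. Here $\varphi(0)=0$, and $\varphi\in[0,\pi]$ because the slices are caps. Put
$$w=\sin\varphi,\qquad C=\cos\varphi,\qquad \kappa=\varphi',\qquad\lambda=w\cot\theta,\qquad E=\kappa-\lambda .$$
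The principal curvatures in the cylinder are $\kappa$ and $\lambda$. The Euler–Lagrange equation, with multiplier $\Lambda$, gives
$$t'=-w,\qquad\theta'=C,\qquad \kappa+(m-1)\lambda+aC=H:=\Lambda f,\qquad H'=-cwH .\tag{3}$$
On the axis $E=0$. Since $\kappa(0)\ge0$, we have $H>0$.

Suppose $w$ vanishes at an interior point. Then $\kappa=0$ there, and ODE uniqueness shows that the component is a centered sphere. There is then no other component, since at the outermost point of the remaining boundary the generalized mean curvature would be negative. So $\Omega^*$, and hence $\Omega$, is a centered ball.

**From now on the minimizer is not a centered ball.** Thus $w>0$ on $(0,L)$. Either $L<\infty$ and the curve ends with $(\theta,\varphi)=(\pi,0)$ or $(0,\pi)$, or $L=\infty$ and $t\to-\infty$.

Differentiating $\lambda$ and $E=H-aC-m\lambda$ gives
$$\lambda'=C(E\cot\theta-w),\qquad E'=\big((m-1)cw-mC\cot\theta\big)E+SwC+Dw\kappa .\tag{4}$$

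**Lemma 2.** *If $L=\infty$ and $C$ does not change sign for large $s$, then $\theta\to\pi/2$. In the power case, moreover,*
$$\frac Hc=C+a\int_s^\infty wC+(m-1)\int_s^\infty w\lambda .\tag{5}$$

*Proof.* Since $\theta$ is eventually monotone, $\int|C|<\infty$. By (3),
$$C'=-wH+awC+(m-1)w^2\cot\theta .$$
The first two terms are integrable, because $wH\,ds=-\Lambda\,dr$ and $a$ is bounded. Also $\int w^2=\infty$. As $C$ is bounded, the limit of $\theta$ must be $\pi/2$. Integrating up to a sequence of points along which $C\to0$ gives (5). ∎

## 3. Two monotonicity formulas

**Lemma 3.** *If $S_0\le mcD$, then $E<0$ at every point where $\varphi=\pi/2$.*

*Proof.* Let $Z=E+DC=H-mcC-m\lambda$. Equations (3) and (4) give
$$\big(f^{m-1}\sin^m\theta\;Z\big)'=f^{m-1}\sin^m\theta\,\big[(S_0-mcD)\,wC+mD\,C^2\cot\theta\big],\tag{6}$$
$$m\kappa=H-aC+(m-1)E .\tag{7}$$
Suppose $C=0$ and $E\ge0$ at $s_1$. By (7), $\kappa(s_1)>0$. So $C<0$ on a maximal interval $(s_1,s_2)$, on which $\theta$ decreases.

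While $\theta\ge\pi/2$ we have $Z\ge H>0$. While $\theta<\pi/2$ the right side of (6) is positive. Hence $Z>0$ on $(s_1,s_2)$. It follows that $E>0$ there, and $\kappa>0$ by (7).

Thus $\varphi$ keeps increasing, which forces $s_2=L<\infty$ and $\theta(L)=0$. Then $f^{m-1}\sin^m\theta\,Z$ is positive and increasing near $L$, yet tends to $0$. This is a contradiction. ∎

Now put
$$G(\varphi)=\int_0^\varphi\sin^{m+1}x\,dx,\qquad M=f^{m-1}\big(w^mE-D\,G(\varphi)\big).$$
Use (4), $w'=C(E+\lambda)$ and $(f^{m-1}D)_t=f^{m-1}(S+mcD-S_0)$. The result is
$$M'=f^{m-1}\big[m\,w^{m-1}CE^2+S\,w^{m+1}C+(S+mcD-S_0)\,wG\big].\tag{8}$$

**Proof of Theorem C.** First let $\psi_r>0$, and suppose that a minimizer is not a centered ball. On the initial arc where $C>0$, (8) shows that $M$ is nondecreasing, with $M(0)=0$. Hence $E>0$ there, and $M$ is strictly increasing. By Lemma 3 this arc is the whole curve.

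If $L<\infty$, then $\varphi(L)=0$ and $M(L)=0$, which is impossible. If $L=\infty$, Lemma 2 gives $\theta<\pi/2$. Then $\kappa>E\ge M/f^{m-1}$ is bounded away from zero for large $s$, which is also impossible. So every minimizer is a centered ball.

In general, $\psi+\varepsilon r^2$ satisfies (2) and has minimizers by Lemma 1. These are centered balls. Letting $\varepsilon\to0$ shows that centered balls minimize among bounded sets for $\psi$. Truncation does not increase perimeter, since $v(R)\le P_R$. So they minimize among all sets. ∎

**Proof of Theorem A(1).** If $S=0$, then $S_0=cD$ and Theorem C applies. In general fix $p=D/c$, so that $S=m-c^2(m+p)$. Up to constant factors,
$$V=\int r^{m+p}\,\mathbf 1_\Omega\,dr\,d\omega,\qquad P=\int r^{m+p}\sqrt{|\partial_r\mathbf 1_\Omega|^2+(cr)^{-2}|\nabla_\omega\mathbf 1_\Omega|^2}.$$
Decreasing $c$ cannot decrease this perimeter, and leaves it unchanged for centered balls. So the case $S>0$ follows from the case $S=0$. ∎

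## 4. The position of the origin

Sections 4–6 treat the power case with $S<0$. Centered balls are then unstable [1, Theorem 4.1]. Lemma 3 applies, because $S_0=S+cD<mcD$.

Put $\varrho=-S/D>0$. Since $D+S=(a+m)(1-c)$, the numbers $\varrho-1$ and $c-1=l-k$ have the same sign. Define
$$\Phi=e^{(a-c)t}\sin^m\theta\;E,\qquad X=\frac\lambda C=\tan\varphi\cot\theta\quad\text{where }C>0 .$$
By (4),
$$\Phi'=De^{(a-c)t}\sin^m\theta\;w\,(\lambda-\varrho C),\qquad X'=\frac{E\cot\theta}{C^2}+w(X^2-1).\tag{9}$$
We have $X(0)=\kappa(0)$. Also $\Phi\to0$ at both ends of the curve, because $a>c$ and $E\sin\theta$ is bounded.

**Lemma 4.** *Suppose that at some $s_*\in[0,L)$ with $C>0$, either*

* *(−) $\Phi\le0$ and $X\le\min(1,\varrho)$, or*
* *(+) $\Phi\ge0$ and $X\ge\max(1,\varrho)$.*

*Then $\varrho=1$ and $\varphi=\theta$ on $[s_*,L)$.*

*Proof.* Let $[s_*,s^*)$ be the maximal interval on which $C>0$. We first show that each condition persists there.

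For (−), let $g(s)$ be the maximum of $(X-\min(1,\varrho))_+$ on $[s_*,s]$. On compact subintervals, the first equation in (9) gives $E\le Kg\sin\theta$. This holds also when $s_*=0$, since $\theta\sim s$ there. Wherever $X>\min(1,\varrho)$ we have $\cot\theta>0$, and so $X'\le K'g$. Gronwall's inequality gives $g=0$, and therefore $\Phi$ is nonincreasing. For (+), the same argument with reversed signs applies as long as $X>0$, and hence throughout.

Suppose $s^*<L$, so that $C(s^*)=0$. In case (+) this contradicts Lemma 3. In case (−) we get $\lambda(s^*)\le0$, so $E=H-m\lambda>0$ there, contradicting $\Phi\le0$.

Thus $s^*=L$, and $|\Phi|$ is nondecreasing with limit $0$. So $\Phi\equiv0$, and (9) gives $X\equiv\varrho=1$. ∎

**Proposition 5.**

* *(a) If $c=1$, the surface is a sphere through the origin.*
* *(b) If $c<1$, then $L<\infty$, $\theta(L)=\pi$, and $C>0$, $E>0$ on $(0,L)$. Also $\kappa(0)>\varrho$.*
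* *(c) If $c>1$, then $L<\infty$, $\theta(L)=0$, and $\theta<\min(\varphi,\pi/2)$ on $(0,L)$. Also $1<\kappa(0)<\varrho$, and $E<0$ at interior points where $C\ge0$.*

*Proof.* (a) Lemma 4 applies at $s=0$, so $\varphi=\theta$. Then $e^t$ is a constant multiple of $\cos\theta$.

For (b) and (c) we use the identity
$$(e^{-t}\cos\theta)'=e^{-t}\sin(\varphi-\theta).\tag{10}$$

(b) Lemma 4 gives $X(0)>\varrho$, so $\Phi>0$ initially. At a first zero of $\Phi$ on the initial arc where $C>0$, we would have $X\le\varrho$, which Lemma 4 excludes. So $E>0$ on this arc. By Lemma 3, the arc is the whole curve.

Suppose $L=\infty$. Then $\theta\uparrow\pi/2$ by Lemma 2. The function $y=w/\sin\theta$ satisfies $y'=CE/\sin\theta>0$ and has limit at most $1$. Hence $\varphi<\theta$ and $\lambda<C$. By (10), $\cos\theta=O(e^t)=o(H)$.

Now (5) gives $H/c\le C+(a+m-1)\cos\theta$, so $C\ge H/(2c)$ for large $s$. Therefore
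$$\frac\pi2-\theta=\int_s^\infty C\ge\frac1{2c}\int_s^\infty wH=\frac H{2c^2}.$$
This contradicts $\cos\theta=o(H)$.

(c) Lemma 4 gives $1<X(0)<\varrho$. At a zero of $C$, Lemma 3 gives $\Phi<0$ and $m\lambda=H-E>0$. So $\Phi<0$ and $X>1$ just after the start of any maximal arc on which $C>0$.

Both inequalities persist along the arc, since a first failure would give (−) or (+). Thus $\theta<\varphi<\pi/2$ on such arcs, and $\theta<\pi/2$ at zeros of $C$. Where $C\le0$, $\theta$ is nonincreasing. This proves $\theta<\min(\varphi,\pi/2)$.

Suppose $L=\infty$. By (10), $\cos\theta\ge Ke^t$ with $K>0$, so $H=o(\cos\theta)$. For large $s$ we then have $\kappa=H-(m-1)\cot\theta<0$ at every zero of $C$. So $C$ eventually has one sign. By Lemma 2, $\theta\to\pi/2$, so that sign is positive. Since $w>\sin\theta$, (5) gives $H/c\ge a\cos\theta$, a contradiction. ∎

**From the curve to the set.** Let $\Omega_0$ be the bounded domain enclosed by this surface. The slices of $\Omega^*$ are caps, so $\Omega^*$ and $\Omega_0$ agree at every radius met by the curve. In case (a) they are therefore equal.

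By scaling, minimizers minimize $P/V^{a/(a+c)}$. In case (b), $\Omega^*\subset\Omega_0$ and $P(\Omega_0)\le P(\Omega^*)$, so $\Omega^*=\Omega_0$. In case (c), $\Omega_0\subset\Omega^*$ and $P(\Omega^*)=P(\Omega_0)+P(\Omega^*\setminus\Omega_0)$. Strict concavity of $V^{a/(a+c)}$ again gives $\Omega^*=\Omega_0$.

Since $P(\Omega)=P(\Omega^*)$ and the weight is positive, equality holds in (S1) for every radial Borel set avoiding the origin. So the Euclidean perimeters of $\Omega$ and $\Omega^*$ agree. As $w>0$, (S2) shows that $\Omega$ is a rotation of $\Omega_0$.

This proves Theorem A except for uniqueness when $c\ne1$.

Near an endpoint with $\theta=0$, the system (3) reads
$$(w\sin^{m-1}\theta)_\theta=(H-aC)\sin^{m-1}\theta,\qquad H_\theta=-cHw/C .$$
By Gronwall's inequality, **the value of $H$, or equivalently of $\kappa$, at such an endpoint determines the curve up to dilation.** It remains to show that any two minimizers have the same $\kappa(0)$.

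## 5. Uniqueness for $l_*<l<k$

We use $\theta\in[0,\pi]$ as the variable. Put $y=w/\sin\theta$ and
$$B(w)=\frac{D\,G(\varphi)}{w^{m+1}}=D\int_0^1\frac{w\,x^{m+1}}{\sqrt{1-w^2x^2}}\,dx,\qquad \zeta=\frac Ew-B(w).\tag{11}$$
Both $B$ and $B_w$ are positive on $(0,1)$. The function $\zeta$ is bounded, because $w\ge y(0)\sin\theta$, $\max w<1$, and $E$ vanishes at both ends.

By (4), with $\rho=E/w=\zeta+B$,
$$(w^{m+1}\zeta)_\theta=w^{m+1}\big[m\rho^2+(m-1)c\rho\tan\varphi+S\big].$$
Hence
$$(\log y)_\theta=\zeta+B(w),\qquad(\zeta\sin^{m+1}\theta)_\theta=\big(S+F(\zeta,w)\big)\sin^{m+1}\theta,\tag{12}$$
where $F(\zeta,w)=(\zeta+B)\big(mB-\zeta+(m-1)c\tan\varphi\big)$. Whenever $\zeta+B(w)\ge0$,
$$F_w=B_w\big[(m+1)B+(m-1)(\zeta+B+c\tan\varphi)\big]+(m-1)c\,(\zeta+B)\sec^3\varphi>0 .$$
Along a minimizer $\zeta+B=E/w>0$. This inequality is preserved when $w$ is increased with $\zeta$ fixed.

Suppose two minimizers have $\kappa_1(0)>\kappa_2(0)$, that is, $y_1(0)>y_2(0)$. Let $\Delta=(\zeta_1-\zeta_2)\sin^{m+1}\theta$. As long as $y_1>y_2$, we have $F(\zeta_2,w_1)>F(\zeta_2,w_2)$. So (12) gives $\Delta_\theta>\beta\Delta$, where $\beta$ is a bounded difference quotient of $F(\cdot,w_1)$.

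Thus $\Delta\exp(-\int_0^\theta\beta)$ increases strictly from $0$. Then $\zeta_1>\zeta_2$, and $y_1/y_2$ increases by (12). The comparison therefore continues to $\theta=\pi$ and gives $\Delta(\pi)>0$. But $\Delta(\pi)=0$. This proves uniqueness in Theorem A(2). ∎

## 6. Uniqueness for $l>k$

Here $c>1$ and $a>m$. We first use stability to show that $\varphi$ is a global parameter. We then prove two curvature estimates and use them to compare two minimizers. Put
$$\eta=-E=\lambda-\kappa,\qquad\sigma=-S=ac-m,\qquad\Pi=\eta\lambda/w^2 .$$

**Lemma 6.** *There is $s_1$ such that $C>0$ on $[0,s_1)$ and $C<0$ on $(s_1,L]$. Moreover $\kappa>0$, $\kappa\ge C$ and $\eta>0$ on $(0,L)$.*

*Proof.* Let $J=e^{at}\sin^{m-1}\theta$. From (3),
$$(Jw)'=J(HC-a),\quad (JC)'=J\big((m-1)\cot\theta-wH\big),\quad (J\kappa)'=J\Big(\frac{(m-1)wC}{\sin^2\theta}-cwH\Big).\tag{13}$$
Up to a common factor, $P=\int J\,ds$ and $\Lambda V=(a+c)^{-1}\int JHC\,ds$. Under the variation $t\mapsto t+\varepsilon\chi(s)$, the second derivative of $P-\Lambda V$ is
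$$\int J\big[a^2\chi^2-2aw\chi\chi'+C^2\chi'^2-(a+c)HC\chi^2\big]\,ds .$$
Integrate by parts using (13), and write $d\mu=JHC\,ds$. Minimality gives
$$Q(\chi):=\int JC^2\chi'^2\,ds-c\int\chi^2\,d\mu\ \ge0\qquad\text{if }\int\chi\,d\mu=0 .\tag{14}$$
By approximation, $\chi$ may be piecewise Lipschitz with jumps at zeros of $C$. Indeed, smoothing such a jump over a length $\varepsilon$ costs $O(\varepsilon)$. In particular, there cannot be two such functions with $Q<0$ that live on disjoint intervals.

*Step 1.* The indicator of any component of $\{C>0\}$ has $Q<0$. So there is only one component, $[0,s_1)$.

On $[s_1,L)$, (13) shows that $J\kappa$ decreases strictly, with limit $0$. Hence $\kappa>0$ there, and $C<0$ on $(s_1,L]$. By (9), $\Phi$ increases strictly to $0$ on this interval, so $\eta>0$ there. On $(0,s_1)$, $\eta>0$ by Proposition 5.

*Step 2.* On $[0,s_1)$ define
$$\mathcal A\chi=\frac{(JC^2\chi')'}{JHC}+c\chi,\qquad\chi_\pm=\frac{e^{\pm t}\cos(\varphi\mp\theta)}{C}.$$
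These functions come from the special conformal field and the translation along the axis. By (13),
$$\big(J(\kappa\mp C)\big)'=J\Big[(m-1)\frac{\sin(\varphi\mp\theta)\cos(\varphi\pm\theta)}{\sin^2\theta}-(c\mp1)wH\Big].\tag{15}$$
Differentiating $\chi_\pm$ and then using (15) and (3), we obtain
$$\chi_\pm'=\pm\frac{e^{\pm t}\sin\theta\,(\kappa\mp C)}{C^2},\qquad \mathcal A\chi_\pm=e^{\pm t}\Big[(c\pm1)\cos\theta\mp\frac{(a\pm m)\cos(\varphi\pm\theta)}H\Big].$$
Thus $\mathcal A\chi_->0$. The restriction of $\chi_-$ to a component of $\{\chi_->0\}$ has $Q=-\int\chi_-\,\mathcal A\chi_-\,d\mu<0$. So there is only one such component. In other words, with $\omega=\varphi+\theta$, the set $\{\omega<\pi/2\}$ is an initial interval.

*Step 3.* We have $\kappa>C$ at $0$ and at $s_1$. Suppose $(\alpha,\beta)\subset(0,s_1)$ is a component of $\{\kappa<C\}$. At $\beta$ the derivative of $J(\kappa-C)$ is nonnegative, so (15) gives $\omega(\beta)<\pi/2$. By Step 2, $\omega<\pi/2$ on $(\alpha,\beta)$.

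On this interval $\lambda>C$, so
$$2H>2\kappa+2(a+m-1)C>(a+m)(\kappa+C).$$
Consequently
$$He^{-t}(\mathcal A\chi_+)'=\big[(a+m)(\kappa+C)-(c+1)H\big]\sin\omega-(a+m)(c-1)\,w\cos\omega<0 .$$
So $\chi_+$ and $\mathcal A\chi_+$ both decrease strictly on $(\alpha,\beta)$.

Extend $\chi_+|_{[\alpha,\beta]}$ continuously by constants to $[0,s_1]$, subtract its $\mu$-mean there, and extend by zero. Call the result $\chi$. If $\bar\chi$ is the $\mu$-mean of $\chi_+$ on $(\alpha,\beta)$, then
$$Q(\chi)\le\int_\alpha^\beta JC^2\chi_+'^2\,ds-c\int_\alpha^\beta(\chi_+-\bar\chi)^2d\mu=-\int_\alpha^\beta(\chi_+-\bar\chi)\,\mathcal A\chi_+\,d\mu<0 .$$
The equality uses $\chi_+'(\alpha)=\chi_+'(\beta)=0$, and the last step is Chebyshev's integral inequality. This contradicts (14). ∎

In the present notation, (4) reads
$$\lambda'=-wC(1+\Pi),\qquad\eta'=\big((m-1)cw-mC\lambda/w\big)\eta+\sigma wC-Dw\kappa .\tag{16}$$
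Near each endpoint, $\eta$ is a smooth even function of the distance to that endpoint and vanishes there. Comparing leading terms in (16) gives
$$(m+2)\,\Pi(0)=\sigma-D\kappa(0)>0,\qquad(m+2)\,\Pi(L)=\sigma+D\kappa(L).\tag{17}$$

**Lemma 7.** *On $(0,s_1]$,*
$$(m+1)C\,\Pi+C\eta/\lambda\le\sigma C+(m-1)c\,\eta .\tag{18}$$
*On $(s_1,L]$,*
$$U:=(m-1)c(\lambda+\eta)+2C\big[ac-(m+1)(1+\Pi)\big]>0 .\tag{19}$$

*Proof of (18).* On $(0,s_1)$ let $u=\cot\theta$ and $v=\cot\varphi$, so that $0<v<u$. It suffices to show $\eta g<\sigma$, where
$$g=\frac{(m+1)u+1/u}{w}-\frac{(m-1)c}{C}.$$
As $s\to0$, $\eta g\to(m+1)\Pi(0)<\sigma$. At a point where $\eta g=\sigma$, (16) gives $\eta'/\eta<C(u+1/u)$. Hence
$$\frac{(\eta g)'}{\eta}<\Big(u+\frac1u\Big)\Big(\frac{2v}u-(m-1)c\Big)-\kappa\Big[\frac{C\,((m+1)u+1/u)}{w^2}+\frac{(m-1)cw}{C^2}\Big].$$
Use $(m-1)c>1$, $\kappa\ge C$ and $2v/u-1\le v^2/u^2$. The right side is then at most
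$$\Big(u+\frac1u\Big)\frac{v^2}{u^2}-\frac{v^2}u-\frac1v=\frac{v^2}{u^3}-\frac1v<0 .$$
So $\eta g$ cannot reach $\sigma$ from below.

*Proof of (19).* At $L$, the inequality $H>0$ gives $m\lambda>a$, and (17) gives $(m+2)(1+\Pi)>ac$. Therefore
$$U(L)>ac\Big(\frac{m-1}m-\frac2{m+2}\Big)\ge0 .$$
It now suffices to show that $U'<0$ at every zero of $U$ in $(s_1,L)$.

Put $x=-C>0$ and $q=x(1+\Pi)$. By (3),
$$U=2cH-(m+1)c\kappa+2(m+1)q .$$
Let a dot denote $w^{-1}d/ds$. Then $\dot H=-cH$, $\dot x=\kappa$, $\dot\lambda=q$, and
$$\dot\kappa=a\kappa-cH-(m-1)q,\qquad\dot q=\kappa(1+\Pi)+\frac x{w^2}\big(q\eta+\lambda\dot\eta+2x\kappa\Pi\big).$$
Let $d=a-(m+1)c/2$, so that $d>c/2$. At a zero of $U$ we have $\dot\kappa=d\kappa+2q$ and $\dot\eta=-d\kappa-q$. Substituting,
$$\dot U=(m+1)\kappa\Big\{2(1+\Pi)-c(c+d)+\frac{2x}{w^2}\big[x(\Pi-1)-d\lambda\big]\Big\}.$$
At such a point $H>0$ gives $2q<c\kappa$. Hence $x(\Pi-1)<q<d\lambda$. Moreover, $U=0$ gives
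$$2acx=(m-1)c(\lambda+\eta)+2(m+1)q>4mq .$$
So $2(1+\Pi)<ac/m<c(c+d)$. Thus $\dot U<0$. ∎

**The comparison.** By Lemma 6, we may regard (16) as a system for $(\lambda,\eta)$ in the variable $\varphi\in(0,\pi)$. Here
$$\kappa=\lambda-\eta,\qquad H=m\lambda-\eta+aC .$$
Let $\nu=1$ for $\varphi\le\pi/2$ and $\nu=0$ for $\varphi>\pi/2$. Define the continuous functions
$$h=\lambda+\nu C,\qquad Y=\eta h .$$
Taking left derivatives at $\pi/2$, we have
$$\frac{d\log H}{d\varphi}=-\frac{cw}\kappa,\qquad\frac{d\log Y}{d\varphi}=\Xi(\varphi,\lambda,\eta),\tag{20}$$
where
$$\Xi=\frac1\kappa\Big[(m-1)cw-\frac{mC\lambda}w+\frac{\sigma wC}\eta-\frac{C\lambda\eta/w+wC}{h}\Big]-\frac{Dw}\eta-\frac{\nu w}h .$$

**Lemma 8.** *Suppose two minimizers satisfy $Y_1=Y_2$ and $H_1>H_2$ at some $\varphi$. Then $\Xi_1<\Xi_2$ there.*

*Proof.* Fix $\varphi$. The vector field $\delta=h\,\partial_\lambda-\eta\,\partial_\eta$ preserves $Y$ and increases $\lambda$, $H$ and $\kappa$. So an orbit of $\delta$ runs from the second point to the first. Along it, $\kappa>0$ and $\kappa\ge C$.

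The estimates of Lemma 7 also hold along this arc. If $\nu=0$, then $\delta U=(m-1)c\kappa>0$. If $\nu=1$, then (18) says
$$(m+1)C\lambda/w^2+C/\lambda\le\sigma C(\lambda+C)/Y+(m-1)c .$$
The left side is convex in $\lambda$, the right side is affine, and the inequality holds at both ends.

It remains to show that $\mathcal R:=-\kappa^2\,\delta\Xi/w$ is positive. Since $\delta h=h$ and $\delta\kappa=h+\eta$, differentiation gives
$$\begin{aligned}\mathcal R={}&(m-1)c(h+\eta)+\sigma C\Big(2+\frac{\nu C}\eta\Big)+\frac{D\kappa^2}\eta\\&-\frac{C\eta}{w^2}\Big[m(h+\lambda)+\eta+\frac{\lambda(\lambda+\kappa)}h\Big]-\frac{C(h+\lambda)+\nu\kappa^2}h .\end{aligned}$$
For $\nu=0$ this equals $U+D\kappa^2/\eta$, which is positive.

For $\nu=1$, put $z=C/\lambda\ge0$ and $\gamma=(m-1)c>1$. Since $\lambda+\kappa\ge h$, the square bracket is at most
$$2(m+1)\lambda+(m-1)C\le(m+1)(2+z)\lambda .$$
The last fraction equals $h-\eta(\lambda+\kappa)/h$, which is at most $h-\eta$. Using (18) and $C/\eta\ge z$, we conclude that
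$$\begin{aligned}\mathcal R&>\gamma(h+\eta)+\sigma C(2+z)-(2+z)\big(\sigma C+(\gamma-z)\eta\big)-h+\eta\\&=(1+z)\big[(\gamma-1)\kappa+z\eta\big]>0 .\qquad∎\end{aligned}$$

**End of the proof of Theorem A.** Suppose two minimizers have $\kappa_1(0)>\kappa_2(0)$. As $\varphi\to0$,
$$H\to m\kappa(0)+a,\qquad Y/w^2\to\Pi(0)\big(1+1/\kappa(0)\big).$$
By (17), for small $\varphi>0$ we have
$$H_1>H_2,\qquad Y_1<Y_2 .\tag{21}$$
Suppose (21) first fails at some $\varphi<\pi$. At fixed $\varphi$ and $H$, the quantity $Y$ increases with $\eta$, and $\kappa$ decreases with $\eta$. There are three cases.

* If both inequalities become equalities, then $(\lambda,\eta)$ agree. The two solutions coincide, which is impossible.
* If only $H_1=H_2$, then $\kappa_1>\kappa_2$. By (20), $\log(H_1/H_2)$ has positive derivative while reaching $0$ from above, which is impossible.
* If only $Y_1=Y_2$, then by Lemma 8, $\log(Y_1/Y_2)$ has negative left derivative while reaching $0$ from below. This is impossible too.

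So (21) holds on $(0,\pi)$. As $\varphi\to\pi$, we have $H\to m\kappa(L)-a$ and $Y/w^2\to\Pi(L)$. The first inequality in (21) gives $\kappa_1(L_1)\ge\kappa_2(L_2)$. The second, with (17), gives the reverse inequality.

The curves thus have the same curvature at their inner endpoints, so they agree up to dilation. This contradicts $\kappa_1(0)>\kappa_2(0)$ and completes the proof of Theorem A. ∎

## 7. Sectors: proof of Theorem B

We use the following facts from [6].

* Minimizers exist and are centered arcs, semicircles through the origin, or undularies (Proposition 2.4, Lemma 4.7).
* A minimizing undulary meets both sides orthogonally, and its radius has no interior critical point (Propositions 3.4 and 3.5).
* Arcs do not minimize for $\theta_0>\theta_1$, and semicircles do not minimize for $\theta_0<\theta_2$ (Propositions 4.16 and 4.10).

Here $\theta_1<\theta_2$ are the explicit numbers in Theorem B. Let $T$ denote the half-period of an undulary, the angle between consecutive critical points of its radius. It suffices to prove the following.

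**Proposition 9.** *Up to dilation and rotation, periodic undularies form a one-parameter family. Their half-period $T$ is strictly monotone in the parameter and has range $(\theta_1,\theta_2)$.*

*Proof.* On a half-period with decreasing radius, (3) and (13) hold with $m=c=1$, $a=p+1$ and $D=p$. The second identity in (13) integrates to $C=k_1e^t+k_2e^{-at}$. Since $C=1$ at both ends, $k_1$ and $k_2$ are positive. After a dilation,
$$C=\varepsilon\Psi(t),\qquad\Psi(t)=\frac{ae^t+e^{-at}}{a+1},\qquad0<\varepsilon<1 .$$
Conversely, each such $\varepsilon$ defines an undulary, and $\max w=\sqrt{1-\varepsilon^2}$.

*Monotonicity.* Differentiating $w_\theta=H-aC$ gives the Liénard equation
$$w_{\theta\theta}-p\tan\varphi\;w_\theta+aw=0,\qquad w(0)=w(T)=0,\qquad w>0\text{ on }(0,T).$$
Let $B$ be as in (11) with $m=1$, so that $wB_w+2B=p\tan\varphi$. Put $\xi=w_\theta/w-B(w)$. Then
$$w_\theta=w(\xi+B),\qquad\xi_\theta=-(a+\xi^2-B^2).\tag{22}$$
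Since $w_\theta\ne0$ at both ends, $\xi$ runs from $+\infty$ to $-\infty$.

At a zero of $\xi_\theta$ we would have $|\xi|<B$, and hence $\xi_{\theta\theta}=2BB_w\,w(\xi+B)>0$. So $\xi_\theta$ would remain positive afterwards, which is impossible. Thus $\xi_\theta<0$.

Each undulary is therefore a graph $w=W_\varepsilon(\xi)$ over $\xi\in\mathbb R$, and
$$T(\varepsilon)=\int_{-\infty}^{\infty}\frac{d\xi}{a+\xi^2-B(W_\varepsilon(\xi))^2}.$$
Distinct orbits of (22) are disjoint, and $\max W_\varepsilon=\sqrt{1-\varepsilon^2}$. So $W_\varepsilon$ decreases strictly with $\varepsilon$ at every $\xi$. As $B$ is increasing, $T$ is strictly decreasing. It is continuous because $w_\theta(T)\ne0$.

*Limits.* As $\varepsilon\to1$, $W_\varepsilon\to0$ uniformly, so $T\to\pi/\sqrt a=\theta_1$.

For $\varepsilon\to0$, write $T=\int_{\varepsilon\Psi<1} C(1-C^2)^{-1/2}\,dt$. The part with $|t|\le1$ tends to $0$. On each of the two remaining branches, take $C$ as the variable. The integrand becomes $|\Psi/\Psi_t|\,(1-C^2)^{-1/2}$. The factor $|\Psi/\Psi_t|$ is bounded and tends to $1$ on one branch and $1/a$ on the other. By dominated convergence,
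$$T\to\frac\pi2\Big(1+\frac1a\Big)=\theta_2 .\qquad∎$$

## References

1. A. Alvino, F. Brock, F. Chiacchio, A. Mercaldo, M. R. Posteraro, *Some isoperimetric inequalities on $\mathbb R^N$ with respect to weights $|x|^\alpha$*, J. Math. Anal. Appl. 451 (2017), 280–318.
2. W. Boyer, B. Brown, G. R. Chambers, A. Loving, S. Tammen, *Isoperimetric regions in $\mathbb R^n$ with density $r^p$*, Anal. Geom. Metr. Spaces 4 (2016); arXiv:1504.01720.
3. F. Cagnetti, M. Perugini, D. Stöger, *Rigidity for perimeter inequality under spherical symmetrisation*, Calc. Var. PDE 59 (2020), 139.
4. G. R. Chambers, *Proof of the log-convex density conjecture*, J. Eur. Math. Soc. 21 (2019), 2301–2332.
5. J. Dahlberg, A. Dubbs, E. Newkirk, H. Tran, *Isoperimetric regions in the plane with density $r^p$*, New York J. Math. 16 (2010), 31–51.
6. A. Díaz, N. Harman, S. Howe, D. Thompson, *Isoperimetric problems in sectors with density*, Adv. Geom. 12 (2012); arXiv:1012.0450, whose numbering we follow.
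7. S. Fan, G.-D. Li, J. Zhang, *Symmetry and symmetry breaking for the general-$p$ Caffarelli–Kohn–Nirenberg inequality*, arXiv:2611.38792.
8. I. McGillivray, *Some isoperimetric inequalities in the plane with radial power weights*, arXiv:2104.01961.
9. F. Morgan, *Regularity of isoperimetric hypersurfaces in Riemannian manifolds*, Trans. Amer. Math. Soc. 355 (2003), 5041–5052.
10. F. Morgan, A. Pratelli, *Existence of isoperimetric regions in $\mathbb R^n$ with density*, Ann. Global Anal. Geom. 43 (2013), 331–365.
11. M. Sabatini, *On the period function of Liénard systems*, J. Differential Equations 152 (1999), 467–487.
12. L. Silini, *Approaching the isoperimetric problem in $H^m_{\mathbb C}$ via the hyperbolic log-convex density conjecture*, Calc. Var. PDE 63 (2024).
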